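\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\KL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Sel}{\mathcal{S}}
\newcommand{\Qb}{\overline{\Q}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cl}{Cl}

\begin{document}
\title[An effective bound for Fermat--Catalan]
{An Effective Bound for the Fermat--Catalan Equation without Class Number
Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q\le p$ be odd primes with $p>1000$. We bound explicitly the coprime
solutions of $x^p+y^p=z^q$ and the rational solutions of Catalan's equation.
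No hypothesis is made on class numbers or Mordell--Weil ranks. Cyclotomy
shows that a solution splits completely in an infinite tower of coverings,
and the Hodge index theorem on these coverings bounds its height.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the Fermat--Catalan equation
\begin{equation}\label{FC}
x^p+y^p=z^q,\qquad x,y,z\in\Z,\quad (x,y)=1,
\end{equation}
with odd prime exponents. If $\zeta$ is a primitive $p$-th root of unity,
every solution gives a solution, with another $z$, of the norm equation
\begin{equation}\label{NE}
\prod_{i=1}^{p-1}(x+\zeta^iy)=p^ez^q,\qquad (x,y)=1,\quad e\in\{0,1\}.
\end{equation}

Darmon and Granville \cite{DG} deduced from Faltings' theorem that \eqref{FC}
has finitely many solutions when $2/p+1/q<1$. Their proof gives no bound. The
equation is solved for $q=p$ by Wiles and for $q=3$ by Darmon and Merel
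\cite{DM}. Chabauty's method settles some small pairs \cite{DS}, \cite{St};
see \cite{RG} for a survey. Mih\u{a}ilescu \cite{Mi} studied \eqref{FC} by
cyclotomy. Under class number conditions he obtained congruences and
\emph{lower} bounds for the solutions. \emph{Upper} bounds for rational points
have come from a small Mordell--Weil rank, as in the method of Demjanenko and
Manin and in \cite{GP}, or from a map to a Hilbert modular variety \cite{Al}.
Neither is known to be available for \eqref{FC} in general.

Our main result is an upper bound which assumes only inequalities on the
exponents.

\begin{theorem}\label{main}
Let $q\le p$ be odd primes with $p>1000$. Every solution of \eqref{NE}
satisfies
\begin{equation}\label{bound}
\max\{|x|,|y|\}\le \exp\exp\exp\exp(p^2).
\end{equation}
\end{theorem}

\begin{corollary}\label{coef}
Let $p,q$ be as above and let $C\ne0$ be an integer with no prime factor
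$\equiv1\bmod p$. Then \eqref{bound} holds for all integer solutions of
$x^p+y^p=Cz^q$ with $(x,y)=1$. In particular it holds for \eqref{FC}.
\end{corollary}
\begin{proof}
Combine Theorem \ref{main} with Lemma \ref{gen} below.
\end{proof}

This falls short of the conjecture that \eqref{FC} has only trivial solutions,
and stronger statements have been claimed. The survey \cite{RG} records an
unrefereed preprint of Bartolom\'e and Mih\u{a}ilescu on the range
$q>3\sqrt{p\log_2p}$, and the disputed $abc$ inequalities of Mochizuki and
coauthors. Very recently, \cite{A1} reports a preprint of OpenAI on an
effective $abc$ conjecture. Moreover \cite{A2} quotes an explicit height bound
for rational points on all plane curves of genus at least two, together with a
report that its Lean proof has been checked. I know these last two results
only through \cite{A1} and \cite{A2}, which treat them as hypotheses. If they
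are correct, they give a much better bound than \eqref{bound}, and what
remains new here is the method, that is, Theorems \ref{rank}--\ref{hodge}.
None of these claims is used below, nor is Faltings' finiteness theorem.

The proof has three steps. The first replaces the class number conditions.

\begin{theorem}\label{rank}
Let $p,q$ be odd primes, $\K=\Q(\zeta)$, and let $\alpha\in\K^\times$ generate
the $q$-th power of an ideal. Let $U\subset\K^\times/\K^{\times q}$ be spanned
by the conjugates of $\alpha$ and of $1-\zeta$. Then
\[
\dim U\le p+3-\sqrt p\qquad\text{and}\qquad
\dim U\le \frac{p+1}2+v_q(h_p^-).
\]
\end{theorem}

The fundamental group attached to \eqref{NE} has $p-2$ generators. The saving
of $\sqrt p$ makes the Galois group acting on it grow more slowly than the
fundamental group itself, and this produces a tower. Let $F$ be a number field
containing the $q$-th roots of unity. By a \emph{tower of length $m$} over $F$
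we mean a chain
\[
Y_m\to\dots\to Y_1\to Y_0=\PP^1
\]
of smooth projective geometrically connected curves over $F$, unramified
outside $\zeta,\dots,\zeta^{p-1}$, in which each step is Galois with
elementary abelian $q$-group. A point of $\PP^1(F)$ \emph{splits} if all the
points of $Y_m$ above it are $F$-rational.

\begin{theorem}\label{tower}
Let $q\le p$ be odd primes with $p>1000$, and let $x,y$ satisfy \eqref{NE}
with $xy\neq0$. There is a number field $F$ of degree at most
$\exp\exp(5p\log^2p)$ with the following property. For every $m\ge1$ there is
a tower over $F$, of length $m$ and degree at least $\exp(2^m)$, in which $0$
and $-y/x$ split.
\end{theorem}

The third step shows that a point of large height cannot split in this way.

\begin{theorem}\label{hodge}
Let $x,y$ be coprime integers with $1\le|x|\le|y|$ and let $h=\log|y|$.
Suppose that $0$ and $-y/x$ split in a tower of length $m$ and degree
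$N\ge h$, over a field of degree $d$. If $B=\log(pq^{2m})\le h/4$, then
\[
\log(h/8)\le 4\,d\,p\,B .
\]
\end{theorem}

Finally we obtain an effective result on Catalan's equation in the rationals.

\begin{theorem}\label{cat}
Let $q<p$ be odd primes with $p>1000$. If $X^p+Y^q=1$ with $X,Y\in\Q$, then
the numerator and denominator of $X$ are at most $\exp\exp\exp\exp(p^2)$ in
absolute value.
\end{theorem}

Several ideas are borrowed. The pairing of Stickelberger's theorem with an
annihilation theorem of Thaine's type comes from the proof of Catalan's
conjecture \cite{Mi1}. The description of the Galois action by cyclotomic
units, and the smallness of its image, go back to Anderson--Ihara \cite{AI}
and Goncharov \cite{Go}. Infinite towers of curves with a split rational point
were studied by Frey, Kani and V\"olklein \cite{FKV}. Keller and Pagano
\cite{KP} construct such towers over $\Q$ by the Golod--Shafarevich method;
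this is the closest work to Theorem \ref{tower}. Imposing infinitely many deep
relations is a standard device \cite{Er}, \cite{HMR}. Our use of the Hodge
index theorem follows Mumford \cite{Mu}, and the transfer of intersection
numbers along \'etale neighbourhoods follows Nori \cite{No} and Bost
\cite{Bo}.

\section{Generalities}

Let $\xi$ be a primitive $q$-th root of unity, $\K=\Q(\zeta)$ and
$\KL=\K(\xi)$. We write $G_p=\Gal(\K/\Q)$, with
$\sigma_a:\zeta\mapsto\zeta^a$, and $G^+=\Gal(\K^+/\Q)$. The group
$\Delta=\Gal(\KL/\K)$ has order prime to $q$, and $\omega$ is the cyclotomic
character modulo $q$. Complex conjugation is $\jmath$. For $q\ne p$ we write
$\jmath=\jmath_p\jmath_q$, where $\jmath_p$ fixes $\xi$ and $\jmath_q$ fixes
$\zeta$. The relative class number of $\K$ is $h_p^-$. All dimensions are over
$\F_q$.

\begin{lemma}\label{gen}
Let $x,y$ be coprime integers. If $x^p+y^p=Cz^q$ with $C$ as in Corollary
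\ref{coef}, then $x,y$ satisfy \eqref{NE}. If they satisfy \eqref{NE}, then
$\alpha=(x+\zeta y)/(1-\zeta)^e$ generates the $q$-th power of an ideal.
\end{lemma}
\begin{proof}
The case $x+y=0$ is immediate. Otherwise, the numbers $x+\zeta^iy$,
$0\le i<p$, are pairwise coprime away from $(1-\zeta)$, and
$(1-\zeta)^2\nmid x+\zeta y$. This gives the second claim. It also shows that
the left side of \eqref{NE}, which is positive, is not divisible by $p^2$. If
a prime $\ell\neq p$ divides it, then $\ell\nmid x+y$ and $-x/y$ has order $p$
modulo $\ell$. Thus $\ell\nmid C(x+y)$, and the first claim follows.
\end{proof}

\section{Cyclotomy and Proof of Theorem \ref{rank}}

Write $(\alpha)=\mathfrak a^q$, and decompose $U=U^+\oplus U^-$ under
$\jmath$.

\subsection{The Plus Part}
The class group can enlarge $U^+$ only to the extent that the cyclotomic units
become dependent modulo $q$-th powers.

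\begin{lemma}\label{plus}
We have $\dim U^+\le(p-1)/2$.
\end{lemma}
\begin{proof}
The $G^+$-module $U^+$ is generated by $\eta=(1-\zeta)(1-\overline\zeta)$ and
$\alpha\overline\alpha$. In the class of $N_{\K/\K^+}\mathfrak a$ choose a
prime $\mathfrak l$ of degree one, lying above $\ell\ne p$. Then
$\mathfrak l^q=(\beta)$, where $\beta$ equals $\alpha\overline\alpha$ modulo
$q$-th powers. Let $E$ be the group of $\{p,\ell\}$-units of $\K^+$ modulo
$\pm1$. It is free abelian, and $E/E^q$ embeds in $\K^\times/\K^{\times q}$.

We use the Rubin--Stark conjecture \cite[Conjecture B$'$]{Ru}. For abelian
extensions of $\Q$ it is a theorem, by work of Burns, Greither and Flach; see
\cite{Bu} and \cite[\S1]{BKS}. Apply it to $\K^+/\Q$ and the set
$\{\infty,\ell,p\}$, in which $\infty$ and $\ell$ split completely. As
auxiliary prime take $\ell'\equiv-1\bmod pq$ with $\ell'\ne\ell$. For a place
$w$ of $\K^+$ put
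$\lambda_w(u)=-\sum_{\sigma\in G^+}\log|u^\sigma|_w\,\sigma^{-1}$. Let
$\zeta(s,\sigma)$ be the partial zeta functions modulo $p$, and define
$\varepsilon\in\mathbb R\otimes\bigwedge^2_{\Z[G^+]}E$ by
\[
(\lambda_\infty\wedge\lambda_{\mathfrak l})(\varepsilon)
=\lim_{s\to0}s^{-2}(1-\ell'^{\,1-s})(1-\ell^{-s})
\sum_{\sigma\in G^+}\zeta(s,\sigma)\sigma^{-1}.
\]
The theorem gives $(\phi\wedge\psi)(\varepsilon)\in\Z[G^+]$ for all
$\phi,\psi\in\Hom_{G^+}(E,\Z[G^+])$.

Since $\zeta(0,\sigma)=0$ and $\zeta'(0,\sigma)=-\frac12\log\eta^\sigma$, the
limit equals $\frac12(1-\ell')\log\ell\cdot\lambda_\infty(\eta)$. Also
$\lambda_{\mathfrak l}(\eta)=0$ and $\lambda_{\mathfrak l}(\beta)=q\log\ell$.
Hence $\varepsilon=\frac{1-\ell'}{2q}\,\eta\wedge\beta$. As $q\nmid1-\ell'$,
\begin{equation}\label{RS}
\phi(\eta)\psi(\beta)\equiv\phi(\beta)\psi(\eta)\bmod q
\qquad\text{for all }\phi,\psi .
\end{equation}
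These homomorphisms are the maps $u\mapsto\sum_\sigma f(u^\sigma)\sigma^{-1}$
with $f\in\Hom(E,\Z)$. Letting $\psi$ vary in \eqref{RS}, we find that
$\beta^{\phi(\eta)}=\eta^{\phi(\beta)}$ in $E/E^q$.

Let $U_0$ be the span of the conjugates of $\eta$. As $f$ varies, the elements
$\phi(\eta)\bmod q$ fill a subspace of $\F_q[G^+]$ of dimension $\dim U_0$. We
have shown that this subspace annihilates the cyclic module $U^+/U_0$.
Therefore $\dim U^+/U_0\le|G^+|-\dim U_0$.
\end{proof}

\subsection{The Minus Part}
\begin{lemma}\label{minus}
We have $\dim U^-\le1+\min\{v_q(h_p^-),\ (p-1)/2+3-\sqrt p\}$.
\end{lemma}
\begin{proof}
The module $U^-$ is generated by $\alpha^{1-\jmath}$ and a root of unity. Send
$u\in U^-$ to the class of the ideal $(u)^{1/q}$. The kernel lies in the minus
part of the units modulo $q$-th powers. This is spanned by roots of unity, so
it has dimension at most one. The image is a cyclic submodule of
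$\Cl(\K)^-[q]$, which gives the first bound.

The image is annihilated by $1+\jmath$ and by the Stickelberger elements
$\theta_b=\sum_{a=1}^{p-1}\lfloor ab/p\rfloor\sigma_a^{-1}$
\cite[Chapter 6]{Wa}. For $2\le b\le\sqrt p$, the first nonzero coefficient of
$\theta_b$ equals $1$ and occurs at $a=\lceil p/b\rceil$. These positions are
distinct, so the $\theta_b$ span a space of dimension
$\lfloor\sqrt p\rfloor-1$ modulo $q$. Each $(1+\jmath)\theta_b$ is a multiple
of the norm, so this space meets $(1+\jmath)\F_q[G_p]$ in at most a line. The
image therefore has dimension at most $(p-1)/2-(\lfloor\sqrt p\rfloor-2)$.
\end{proof}

Theorem \ref{rank} follows by adding Lemmata \ref{plus} and \ref{minus}.

\section{Consequences of Class Field Theory}

In this section and the next, $q\le p$ and $p>1000$. Put
\[
\Sel=\{u\in\KL^\times/\KL^{\times q}:\ q\mid v(u)
\text{ for all finite }v\nmid pq\},
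\]
and let $\Sel'\subset\Sel$ be the subspace on which $\Delta$ acts by
$\omega^{-1}$. Let
\[
\kappa=\frac{q\log(pq)}{8\log q}.
\]
Since $q/\log q$ increases with $q$, we have $\kappa\le p/4$, and
$\kappa\le\frac38\sqrt p$ if $q\le\sqrt p$.

\begin{lemma}\label{hminus}
We have $h_p^-\le2p(p/24)^{(p-1)/4}$. If $q\neq p$, the relative class number
of $\KL'=\K(\xi+\overline\xi)$ is at most $q^{p\kappa}$.
\end{lemma}
\begin{proof}
By Parseval's identity for $a\mapsto a/f-1/2$, the sum of $|B_{1,\chi}/2|^2$
over the odd characters of conductor $f$ is at most $f\varphi(f)/48$. The
field $\KL'$ has $(p-1)/2$ odd characters of conductor $p$ and $(p-1)(q-3)/4$
of conductor $pq$. The mean of $|B_{1,\chi}/2|^2$ is thus at most $p/24$ on
the first set and at most $pq/6$ on the second. The class number formula
\cite[Theorem 4.17]{Wa} and the inequality of means give the first claim, and
\[
h^-(\KL')\le4p(p/24)^{(p-1)/4}(pq)^{(p-1)(q-3)/8}\le(pq)^{pq/8}=q^{p\kappa}.
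\qedhere
\]
\end{proof}

\begin{lemma}\label{selmer}
We have $\dim\Sel\le3.2\,p^2$ and $\dim\Sel'\le p+1+0.69\,p\log p+p\kappa$.
\end{lemma}
\begin{proof}
Let $R=\OO_\KL[1/pq]$. There is an exact sequence of $\Delta$-modules
\[
1\to R^\times/R^{\times q}\to\Sel\to\Cl(R)[q]\to1 .
\]
The dimension of the first term is the number of places above $pq\infty$,
which is at most $pq$. A field of degree $n$ has at most $2^nX^2$ ideals of
norm at most $X$, as one sees from its zeta function at $2$. By Minkowski's
bound its class number is at most $2^n|\mathrm{disc}|$. Hence
\[
\dim\Sel\le pq+pq\log(2pq)/\log q\le3.2\,p^2 .
\]
For $q=p$ the same argument gives $\dim\Sel\le2p$, which proves both claims.

Let $q<p$. At most $p$ places of $\K$ lie above $pq\infty$, because
$q\not\equiv1\bmod p$. By Dirichlet's theorem, $\omega^{-1}$ has multiplicity
at most $p+1$ in $R^\times/R^{\times q}$. Its multiplicity in $\Cl(R)[q]$ is
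at most $\dim A$, where $A$ is the $\omega^{-1}$-part of
$\Cl(\OO_\KL[1/q])\otimes\F_q$. Decompose $A=A_+\oplus A_-$ under $\jmath_p$.

By the theorem of Tate and Keune \cite{Ke}, the group
$(\mu_q\otimes\Cl(\OO_{\K^+(\xi)}[1/q]))_\Delta\cong A_+$ embeds in
$K_2(\OO_{\K^+})\otimes\F_q$. By the Birch--Tate formula \cite{Wi}, the order
of $K_2(\OO_{\K^+})$ is $24p\,|\zeta_{\K^+}(-1)|$ up to a power of $2$, and
this number is an integer. The functional equation bounds it by
$24p\cdot\mathrm{disc}(\K^+)^{3/2}\le p^{3p/4}$. Thus
$\dim A_+\le0.69\,p\log p$.

For $A_-$ we use reflection. It is the Galois group of an unramified Kummer
extension of $\KL$, whose radical is isomorphic to $\Hom(A_-,\mu_q)$. On the
radical $\jmath_q$ acts by $1$ and $\jmath_p$ by $-1$. The minus part of the
units of $\KL$ modulo $q$-th powers is spanned by $\xi$, which $\jmath_p$
fixes. So the radical contains no nontrivial unit class, and it embeds in
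$\Cl(\KL')^-[q]$. Lemma \ref{hminus} gives $\dim A_-\le p\kappa$.
\end{proof}

\begin{proposition}\label{count}
Let $U$ be as in Theorem \ref{rank} and $\tau_0=1/(p-5)$. Then
\[
\tau_0\dim U+\tau_0^2\dim\Sel'+\tau_0^3\dim\Sel\le1-\tau_0 .
\]
\end{proposition}
\begin{proof}
Lemma \ref{selmer} and $\kappa\le p/4$ give
$\tau_0\dim\Sel'+\tau_0^2\dim\Sel\le\kappa+0.7\log p+5.6$. As
$(1-\tau_0)/\tau_0=p-6$, it suffices to show that
\begin{equation}\label{margin}
p+3-\dim U-\kappa\ \ge\ 14.6+0.7\log p .
\end{equation}
If $q\le\sqrt p$, the first bound of Theorem \ref{rank} makes the left side at
least $\frac58\sqrt p$. This suffices for $p>1000$.

If $q>\sqrt p$, the second bound and Lemma \ref{hminus} give
$\dim U\le\frac p2+3+\frac{p\log(p/24)}{4\log q}$. Write $q=p/u$, so that
$u\ge1$ and $\log p\ge2\log u$. The left side of \eqref{margin} is at least
\begin{align*}
\frac{2p\log(24q^2/p)-q\log(pq)}{8\log q}
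&\ge\frac p{8\log q}\Big(2\log24+2\big(1-\tfrac1u\big)\log p-4\log u\Big)\\
&\ge\frac p{8\log q}\Big(2\log24-\frac{4\log u}u\Big)\ge\frac p{2\log p},
\end{align*}
which again suffices.
\end{proof}

\section{Coverings and Proof of Theorem \ref{tower}}

Fix a solution of \eqref{NE} with $xy\ne0$ and put $t=-y/x$. Let $U$ be the
group attached to the number $\alpha$ of Lemma \ref{gen}.

\subsection{The Galois Action}
Let $\Omega$ be the compositum of the finite Galois $q$-extensions of $\Qb(T)$
which are unramified outside $T=\zeta^{-i}$, $1\le i<p$, and whose
ramification indices divide $q$. By Riemann's existence theorem,
$\Pi=\Gal(\Omega/\Qb(T))$ has the pro-$q$ presentation
\begin{equation}\label{pres}
\Pi=\langle\gamma_1,\dots,\gamma_{p-2}\mid
\gamma_1^q,\dots,\gamma_{p-2}^q,\ (\gamma_1\cdots\gamma_{p-2})^q\rangle ,
\end{equation}
where $\gamma_i$ generates an inertia group above $\zeta^{-i}$. Let $I$ be the
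augmentation ideal of $\Lambda=\F_q[[\Pi]]$, and let
$\Pi_k=\{\gamma:\gamma-1\in I^k\}$. Then $[\Pi_i,\Pi_j]\subset\Pi_{i+j}$ and
$\Pi_i^q\subset\Pi_{qi}$, and $\Pi_2$ is the Frattini subgroup. Its fixed
field is
\[
\Omega_1=\Qb(T,g_1,\dots,g_{p-1}),\qquad g_i^q=\frac{1-\zeta^iT}{1-\zeta T}.
\]

The field $\Omega$ is Galois over $\K(T)$. Choose places of $\Omega$ above $0$
and $t$. Their decomposition groups give sections $s_0,s_t$ of
$\Gal(\Omega/\K(T))\to\GG=\Gal(\Qb/\K)$. Normalize $g_i$ to have the value $1$
at the place above $0$; then $s_0(\GG)$ fixes $g_i$. For $\sigma\in\GG$ put
\[
\sigma(\gamma)=s_0(\sigma)\gamma s_0(\sigma)^{-1},\qquad
c(\sigma)=s_t(\sigma)s_0(\sigma)^{-1}\in\Pi .
\]
We have $c(\sigma\sigma')=c(\sigma)\sigma(c(\sigma'))$. Hence
\[
\rho(\sigma)(a,b)=(\sigma(a),\,c(\sigma)\sigma(b))
\]
is a representation of $\GG$ on $\Lambda\oplus\Lambda$. By Kummer theory
$\sigma$ acts on $\Pi/\Pi_2=I/I^2$ as $\omega(\sigma)$. So $\rho(\sigma)$ acts
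on both copies of $I^j/I^{j+1}$ as the scalar $\omega(\sigma)^j$.

Let $\EE_k$ consist of the endomorphisms which map $I^j\oplus I^j$ into
$I^{j+k}\oplus I^{j+k}$ for every $j\ge0$. For $k\ge1$ put
\begin{align*}
\GG_k&=\{\sigma\in\GG:\ \rho(\sigma)-1\in\EE_k\}\\
&=\{\sigma\in\GG:\ c(\sigma)\in\Pi_k\text{ and }
\sigma(\gamma_i)\gamma_i^{-1}\in\Pi_{k+1}\text{ for all }i\}.
\end{align*}
These are open normal subgroups, and $\GG_1=\Gal(\Qb/\KL)$. The map
$\sigma\mapsto\rho(\sigma)-1$ embeds $\GG_k/\GG_{k+1}$ in $\EE_k/\EE_{k+1}$.
Thus $\GG_k/\GG_{k+1}$ is an $\F_q$-space on which $\Delta$ acts by
$\omega^k$, and $\rho(\GG_1)$ is a pro-$q$ group.

\begin{lemma}\label{ram}
The representation $\rho$ is unramified outside $pq$, and
$\dim\GG_1/\GG_2\le\dim U$.
\end{lemma}
\begin{proof}
Let $v\nmid pq$, and let $\OO$ be the completed strict henselization of
$\OO_\K$ at $v$. The branch points are disjoint sections of $\PP^1_\OO$. By
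Grothendieck's specialization theorem \cite[XIII]{SGA}, each finite Galois
subcover of $\Omega$ descends, with all its automorphisms, to a tame cover of
$\PP^1_\OO$ which is \'etale outside these sections. By Abhyankar's lemma it
is given near a branch section by $w^r=1-\zeta^iT$ with $r\mid q$.

The point $0$ meets no branch section. If $t$ meets one, then $x$ is a unit
and $v(1-\zeta^it)=v(x+\zeta^iy)$ is divisible by $q$. So both fibres consist
of points rational over the fraction field of $\OO$. On an inertia group at
$v$, the sections $s_0$ and $s_t$ therefore agree and centralize $\Pi$. This
is the first claim.

Now let $\sigma$ fix $\KL(U^{1/q})$. We show that $\sigma\in\GG_2$. The values
$g_i(t)^q$ lie in $U$, so $s_t(\sigma)$ fixes every $g_i$, and
$c(\sigma)\in\Pi_2$.

Let $w$ be a place of $\Omega$ above $\zeta^{-i}$ with inertia group
$\langle\gamma_i\rangle$. The places of $\Omega_1$ above $\zeta^{-i}$ are
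distinguished by the values of $g_j/g_{j'}$ for $j,j'\ne i$. These values are
$q$-th roots of $(1-\zeta^{j-i})/(1-\zeta^{j'-i})$, so $\sigma$ fixes them.
Hence $s_0(\sigma)w=\delta w$ with $\delta\in\Pi_2$, and
$\sigma(\gamma_i)=\delta\gamma_i^a\delta^{-1}$ for some $a$. Since $\sigma$
acts trivially on $\Pi/\Pi_2$, we have $a\equiv1\bmod q$. Thus
$\sigma(\gamma_i)\gamma_i^{-1}\in[\Pi_2,\Pi]\subset\Pi_3$.
\end{proof}

\begin{proposition}\label{growth}
For every $k\ge1$ we have $\log_q[\GG_1:\GG_{k+1}]\le(p-5)^{k+1}$.
\end{proposition}
\begin{proof}
Let $V$ be the Frattini quotient of $\rho(\GG_1)$, and $V_k$ the image of
$\GG_k$ in it. By Lemma \ref{ram} and Kummer theory, $\Hom(V,\mu_q)$ embeds in
$\Sel$ as a $\Delta$-module. Since $\Delta$ acts on $V_2/V_3$ by $\omega^2$,
\[
\dim V/V_2\le\dim U,\qquad\dim V_2/V_3\le\dim\Sel',\qquad
\dim V_3\le\dim\Sel .
\]
Lift a basis adapted to $V\supset V_2\supset V_3$ to elements
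$\sigma^{(j)}\in\GG_{w_j}$, with weights $w_j\in\{1,2,3\}$. Their images
generate $\rho(\GG_1)$. By Proposition \ref{count},
$\sum_j\tau_0^{w_j}\le1-\tau_0$.

Put $X_j=\rho(\sigma^{(j)})-1\in\EE_{w_j}$. The sum of
$\tau_0^{\text{weight}}$ over all words in the $X_j$ is
$(1-\sum_j\tau_0^{w_j})^{-1}\le\tau_0^{-1}$. So at most $\tau_0^{-k-1}$ words
have weight at most $k$. The finite group $\GG_1/\GG_{k+1}$ embeds in the ring
$\EE_0/\EE_{k+1}$, and it lies in the $\F_q$-span of these words.
\end{proof}

\subsection{The Proof of Theorem \ref{tower}}
Let $k_0=\lceil4p\log p\rceil$, and let $F\supset\KL$ be the fixed field of
$\GG_{k_0}$. By Proposition \ref{growth},
\[
\log[F:\Q]\le p^{k_0+1}\le\exp(5p\log^2p).
\]
For each $k\ge k_0$ choose at most $(p-5)^{k+1}$ elements of $\GG_k$ which
generate $\GG_k/\GG_{k+1}$. Let $\pi:\Pi\to\Gamma$ be the quotient obtained by
imposing, for every chosen $\sigma$, the relations
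\begin{equation}\label{rel}
c(\sigma)=1,\qquad\sigma(\gamma_i)\gamma_i^{-1}=1\quad(1\le i\le p-2).
\end{equation}
The $\sigma$ with $\pi\circ\sigma=\pi$ and $\pi(c(\sigma))=1$ form a closed
subgroup of $\GG$. It contains the chosen elements and $\bigcap_k\GG_k$, hence
all of $\GG_{k_0}$. So, on the fixed field of $\ker\pi$, the restrictions of
$s_0$ and $s_t$ to $\Gal(\Qb/F)$ coincide and commute with $\Gamma$.

Let $\Gamma^{(0)}=\Gamma$, and let $\Gamma^{(m+1)}$ be the Frattini subgroup
of $\Gamma^{(m)}$. The fixed field of $\Gamma^{(m)}\times s_0(\GG_{k_0})$ is
the function field of a geometrically connected curve $Y_m$ over $F$. It is
Galois over $\PP^1$ with group $\Gamma/\Gamma^{(m)}$. The chosen places give
rational points of $Y_m$ above $0$ and $t$, so both points split. It remains
to bound the degree from below.

We use the Golod--Shafarevich inequality in Vinberg's form
\cite[Chapter 7]{Ko}, \cite{Er}. Suppose that a pro-$q$ group has $g$
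generators, and that its relations are divided into sets of $r_k$ elements
lying in the $k$-th term of the above filtration of the free group. Let $b_n$
be the dimension of its completed group algebra modulo the $(n+1)$-st power of
the augmentation ideal, with $b_n=0$ for $n<0$. Then
\begin{equation}\label{GS}
b_n\ge g\,b_{n-1}-\sum_kr_kb_{n-k}.
\end{equation}
For $\Gamma$ we have $g=p-2$. The presentation \eqref{pres} contributes $p-1$
relations with $k=3$, and \eqref{rel} contributes at most $p(p-5)^{k+1}$ for
each $k\ge k_0$. Put $\tau=1/(p-4)$, so that $(p-5)\tau=1-\tau$. Then
\[
\sum_kr_k\tau^k\le(p-1)\tau^3+p^2\sum_{k\ge k_0}(1-\tau)^k
\le\tau+p^3\exp(-k_0/p)\le2\tau .
\]
If $b_{j-1}\le\tau b_j$ for all $j<n$, then \eqref{GS} gives
$b_n\ge(g-2)b_{n-1}=b_{n-1}/\tau$. By induction $b_n\ge(p-4)^n$. Finally,
$\Gamma^{(m)}$ lies in the $2^m$-th term of the filtration of $\Gamma$, so
\[
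[\Gamma:\Gamma^{(m)}]\ge b_{2^m-1}\ge(p-4)^{2^m-1}\ge\exp(2^m).
\]
This proves Theorem \ref{tower}. \qed

\section{Intersection Numbers and Proof of Theorem \ref{hodge}}

We keep the hypotheses of Theorem \ref{hodge}. Let $F$ be the field of the
tower, $t=-y/x$, and $M=\prod_{i=1}^{p-1}(x+\zeta^iy)$. Since $h\ge4B$ we have
$|y|\ge p$, and so $1\le M\le|y|^p$. Choose integers $x_1,y_1$ with
$xy_1-yx_1=1$, and take the local parameters
\[
Z_0=T,\qquad Z_t=\frac1M\cdot\frac{xT+y}{x_1T+y_1}
\]
at $0$ and $t$. At $t$ we have $dZ_t/dT=x^2/M$. For every finite place $v$ of
$F$ and $a\in\{0,t\}$, the disc $|Z_a|_v<1$ contains no branch point. For
$a=t$ this holds because $x+\zeta^iy$ divides $M$.

\subsection{Local Expansions}
The next lemma says that the loss at $q$ depends on the length of the tower,
and not on its degree.

\begin{lemma}\label{local}
Let $a\in\{0,t\}$ and let $v$ be finite. Expansion at any point of $Y_m$ above
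$a$ maps $F(Y_m)$ into the fraction field of $\OO_v[[Z_a/q^{2m}]]$.
\end{lemma}
\begin{proof}
Put $Z=Z_a$ and $A_i=\OO_v[[Z/q^{2i}]]$, which is a factorial ring. Suppose
that $F(Y_i)$ maps into its fraction field; this is clear for $i=0$. The field
$F(Y_{i+1})$ is generated by $q$-th roots of elements $f\in F(Y_i)$.

A prime element of $A_i$, other than a uniformizer of $\OO_v$, corresponds to
a closed point of the disc $|Z|_v<|q|_v^{2i}$. The tower is unramified there,
so this prime occurs in $f$ with an exponent divisible by $q$. Thus
\[
f=c\,f_0^q\,f_1,\qquad c\in F_v^\times,\quad f_0\in\mathrm{Frac}(A_i),\quad
f_1\in1+(Z/q^{2i})A_i .
\]
Our point is rational and unramified, so $f$ is a $q$-th power in $F_v((Z))$.
Hence $c$ is a $q$-th power in $F_v$. Finally
$f_1-1\in q^2(Z/q^{2i+2})A_{i+1}$ and $q^{2k}\binom{1/q}k\in\Z$. The binomial
series therefore gives $f_1^{1/q}\in A_{i+1}$, which completes the induction.
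\end{proof}

\subsection{The Arithmetic Surface}
Let $Q_1,\dots,Q_N$ be the points of $Y_m$ above $0$, and let $P$ be one point
above $t$. Put $y'=|y|/\gcd(y,q^{2m})$.

\begin{proposition}\label{inter}
These points extend to arithmetic divisors on a regular projective model of
$Y_m$ over $\OO_F$, such that
\[
Q_i\cdot Q_j=0\ \ (i\ne j),\qquad Q_j^2=-dB,\qquad P^2\ge-d(B+ph).
\]
The numbers $a_j=P\cdot Q_j$ satisfy
\[
\sum_ja_j=d\log y',\qquad
\sum_ja_j^2\ge d\sum_{\ell^k\| y'}(\log\ell^k)^2 .
\]
\end{proposition}
\begin{proof}
Start from $\PP^1_{\OO_F}$. Above each $v$, blow up the closed point of the
section $0$ successively $v(q^{2m})$ times, and that of the section $t$
successively $v(q^{2m}M)$ times. A blow-up at a common point counts for both.
This is consistent: the sections meet only if $v\mid y$, and then $v(M)=0$. We
obtain a regular model $\mathcal X$. Its completed local ring at the point of
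the section $a$ above $v$ is $A=\OO_v[[Z_a/q^{2m}]]$. The two sections meet
above $v$ with multiplicity $v(y')$.

Let $\mathcal Y$ be the normalization of $\mathcal X$ in $F(Y_m)$. Consider
one of the sections $P,Q_j$, and the completed local ring $A'$ of $\mathcal Y$
at its point above $v$. As $A$ is normal, Lemma \ref{local} gives a retraction
$A'\to A$ of the natural map $A\to A'$. By excellence, $A'$ is a domain of
dimension two, so the retraction is an isomorphism. Thus
$\mathcal Y\to\mathcal X$ is \'etale along all these sections. We resolve the
singularities of $\mathcal Y$, which lie away from them.

It follows that the $Q_j$ are pairwise disjoint. The conormal bundle of a
section above $a$ is freely generated by $d(Z_a/q^{2m})$. For $v\mid y'$ the
section $P$ meets exactly one $Q_j$ above $v$, with multiplicity $v(y')$, and
for $v\nmid y'$ it meets none.

At the infinite places use the discs $|T-a|<1/p$. They are disjoint because
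$|t|\ge1$. They contain no branch point because $0$ and $t$ are real. So their
inverse images are disjoint unions of copies of them. Fix a smooth function
$g$ on $(0,\infty)$, equal to $-\log r$ for $r\le1/2$ and to $0$ for
$r\ge3/4$. For each point $R\in\{P,Q_1,\dots,Q_N\}$, metrize $\OO(R)$ by
putting $-\log\|1\|=g(p|T-a|)$ on the copy around $R$, and $0$ elsewhere.

Distinct sections then have no archimedean intersection. If the conormal
bundle of $R$ is generated by $\lambda\,dT$ with $\lambda\in\Q$, this
generator has norm $|\lambda|/p$ at every embedding. Hence
$R^2=d\log(|\lambda|/p)$. Here $\lambda=q^{-2m}$ for $Q_j$ and
$\lambda=x^2/(q^{2m}M)$ for $P$, which gives the first three assertions.

Each term $v(y')\log Nv$ contributes to exactly one $a_j$. This gives the
value of $\sum a_j$, and also $\sum a_j^2\ge\sum_v(v(y')\log Nv)^2$. If
$\ell^k\|y'$ and $v\mid\ell$ has local degree $d_v$, its term equals
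$d_v\log\ell^k$. Since $\sum_{v\mid\ell}d_v^2\ge d$, the last assertion
follows.
\end{proof}

\subsection{The Proof of Theorem \ref{hodge}}
By the Hodge index theorem of Faltings and Hriljac, an arithmetic divisor $D$
of degree zero on the generic fibre satisfies $D^2\le0$. This holds for
arbitrary smooth metrics \cite{Fa}, \cite{Mo}, and by continuity for real
coefficients. Put
\[
\overline a=\frac1N\sum_ja_j,\qquad W=\sum_j(a_j-\overline a)^2,\qquad
D=P+\sum_j\Big(\frac{a_j-\overline a}{dB}-\frac1N\Big)Q_j .
\]
Then $D$ has degree zero, and Proposition \ref{inter} gives
\[
0\ge D^2=P^2+\frac W{dB}-2\overline a-\frac{dB}N .
\]
As $N\ge h\ge\log y'$, we have $\overline a\le d$ and
$N\overline a^2\le d^2h$. Hence
\[
\sum_ja_j^2=W+N\overline a^2\le d^2B(ph+2B+2)+d^2h\le2d^2pBh ,
\]
and therefore
\begin{equation}\label{smooth}
\sum_{\ell^k\|y'}(\log\ell^k)^2\le2\,d\,p\,B\,h .
\end{equation}

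On the other hand $\log y'\ge h-B\ge3h/4$. By Chebyshev's bound
$\log\mathrm{lcm}(1,\dots,n)\le2n$, the prime powers $\ell^k\|y'$ with
$\ell^k\le h/8$ contribute at most $h/4$ to $\log y'$. The others contribute
at least $h/2$. So the left side of \eqref{smooth} is at least
$\frac h2\log(h/8)$, and Theorem \ref{hodge} follows. \qed

\section{Upper Bounds and Proof of Theorem \ref{main}}

Equation \eqref{NE} is symmetric in $x$ and $y$, so let $|x|\le|y|$ and
$h=\log|y|$. Suppose that \eqref{bound} fails. Then $x\ne0$ and
\begin{equation}\label{large}
\log\log h>\exp(p^2).
\end{equation}
Let $m$ be the least integer with $2^m\ge\log h$. Theorem \ref{tower} gives a
tower of length $m$ and degree at least $h$ in which $0$ and $-y/x$ split,
over a field of degree $d\le\exp\exp(5p\log^2p)$. We have
\[
B\le(2m+1)\log p\le6\log p\cdot\log\log h\le h/4 .
\]
Theorem \ref{hodge} thus applies, and gives
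$\log h\le25\,dp\log p\cdot\log\log h$. Since $\log\log h\le\sqrt{\log h}$, we
obtain
\[
\log\log h\le2\log(25\,dp\log p)\le\exp(6p\log^2p).
\]
For $p>1000$ we have $6\log^2p<p$, so this contradicts \eqref{large}. \qed

\section{Rational Points and Proof of Theorem \ref{cat}}

Write $X=a/c$ and $Y=b/c'$ in lowest terms, with $c,c'>0$. The numbers $X^p$
and $Y^q=1-X^p$ have the same denominator, so $c^p=c'^{\,q}$. Clearing it
gives
\[
c^p+(-a)^p=b^q,\qquad(a,c)=1 .
\]
Corollary \ref{coef} with $C=1$ bounds $|a|$ and $c$. \qed

\end{document}
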